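\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\dlog}{dlog}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{nota}[thm]{Notation}
\newtheorem{nasi}[thm]{}
\newtheorem{step}{Step}
\numberwithin{equation}{thm}

\title[Very free curves on globally $F$-regular threefolds]{The sharp characteristic bound for very free curves on globally $F$-regular threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

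\begin{document}

\begin{abstract}
We show that in characteristic $p>61$ every smooth projective model of a globally $F$-regular threefold contains a curve on which the tangent bundle is ample. The bound is optimal: for $p=61$, and for every prime $7\le p\le 43$, there is a terminal globally $F$-regular Fano threefold for which this fails. These threefolds are not separably rationally connected.
\end{abstract}

\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

Fano varieties in characteristic zero are rationally connected. Globally $F$-regular varieties \cite{Sm} are their natural counterpart in characteristic $p$: they are log Fano, and almost all reductions of a log Fano variety are globally $F$-regular \cite{SS}. Gongyo, Li, Patakfalvi, Schwede, Tanaka and Zong \cite{GLPSTZ} proved that globally $F$-regular threefolds are rationally chain connected for $p\ge 11$. After further work on threefolds \cite{GNT,OPTWX}, Jovinelly, Lehmann and Riedl \cite{JLR} proved this in all dimensions and characteristics.

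Chain connectedness does not provide curves that deform freely. In \cite{GLPSTZ}, separable rational connectedness was obtained for $p\ge 11$ when the minimal model program ends with a fibration over a curve or a surface. The case of $\Q$-Fano threefolds was left open. We show that it behaves quite differently, and we find the last characteristic in which the tangent bundle can fail to be positive.

Call a morphism $s$ from a smooth projective curve, of any genus, to the smooth locus of a variety a \emph{very free curve} if the pullback of the tangent bundle by $s$ is ample. Our main result is the following.

\begin{thm}[Section \ref{s-main}]\label{main}
Let $k$ be an algebraically closed field of characteristic $p>61$. Let $W$ be a smooth projective threefold over $k$ which is birational to a projective globally $F$-regular threefold. Then $W$ contains a very free curve, and $H^0(W,\Omega_W^{\otimes m})=0$ for all $m\ge 1$.
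\end{thm}

The bound cannot be lowered.

\begin{thm}[Section \ref{s-examples}]\label{examples}
Let $k$ be an algebraically closed field of characteristic $p$, where $7\le p\le 43$ or $p=61$. There is a terminal globally $F$-regular Fano threefold $X$ over $k$ such that $H^0(W,\Omega^2_W)\neq 0$ for every smooth projective model $W$ of $X$. In particular, $W$ contains no very free curve and $X$ is not separably rationally connected.
\end{thm}

Thus the case left open in \cite{GLPSTZ} has a negative answer for eleven primes $p\ge 11$. Two questions remain. In the $\Q$-Fano case our curves may have positive genus, so we do not prove separable rational connectedness for $p>61$. That would follow from Theorem \ref{fano} below together with the expectation in \cite[\S 1.1]{JLR} that the genus can always be taken to be zero. We also do not decide the primes $47$, $53$ and $59$; see Remark \ref{three-primes}.

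Koll\'ar \cite{Kol95} discovered that inseparable covers can give Fano varieties with differential forms, and Okada \cite{Okada} applied his method to orbifold Fano threefold hypersurfaces. Our examples are of this kind. Some of Koll\'ar's covers are globally $F$-regular, and \cite{JLR} characterizes the globally $F$-regular varieties which contain very free curves. Kawakami \cite{Kawakami} proved a Bogomolov--Sommese type vanishing for globally $F$-regular threefolds. What is new here is the optimal bound on the characteristic.

\begin{nasi}[The strategy for the main theorem]
The minimal model program and \cite{GLPSTZ} reduce Theorem \ref{main} to the following statement.
\end{nasi}

\begin{thm}[Section \ref{s-main}]\label{fano}
In characteristic $p>61$, every $\Q$-factorial terminal globally $F$-regular Fano threefold contains a very free curve in its smooth locus.
\end{thm}

By \cite{JLR}, we have to exclude $p$-torsion in the class group, and reflexive $1$-forms and $2$-forms on tame covers. A $1$-form produces $p$-torsion, which we exclude by Riemann--Roch. The main point concerns $2$-forms.

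\begin{thm}[Section \ref{s-forms}]\label{bridge}
Let $X$ be a terminal globally $F$-regular Fano threefold in characteristic $p\ge 17$ with a nonzero $2$-form on its smooth locus. Then there are a Fano threefold $Y$ in characteristic zero with canonical singularities and a Weil divisor $L$ on $Y$ such that $-K_Y\sim pL$.
\end{thm}

To prove this, we turn the $2$-form into a derivation of the anticanonical ring of $X$. The Frobenius splitting forces this ring to have the form $B[x]/(x^p-f)$ with $\deg x=1$, and terminality forces the surface $x=0$ to have only rational double points. We obtain $Y$ by lifting $B$ to characteristic zero. The characteristic has now become a Fano index, and Jiang and Liu \cite{JL} have shown that such an index is at most $66$.

\section{Preliminaries}

We work over an algebraically closed field $k$ of characteristic $p>0$, unless stated otherwise. A \emph{Fano variety} is a normal projective variety whose anticanonical divisor is $\Q$-Cartier and ample. Terminal threefold singularities are isolated \cite[Corollary 2.30]{Kol13}. We abbreviate ``smooth point or rational double point'' to RDP. For $p>5$, RDPs are strongly $F$-regular \cite{Hara}.

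\begin{dfn}
A normal $F$-finite scheme $X$ is \emph{globally $F$-regular} if for every effective Weil divisor $E$ the map $\cO_X\to F^e_*\cO_X(E)$ splits for some $e>0$. For affine $X$ this is strong $F$-regularity.
\end{dfn}

We collect some standard properties.

\begin{lem}\label{standard}
Let $X$ be globally $F$-regular, and either a projective variety or the spectrum of a local ring of a variety.
\begin{enumerate}
\item If $D$ is a $\Q$-Cartier Weil divisor, then $\cO_X(D)$ is Cohen--Macaulay. If moreover $X$ is projective and $D$ is nef, then $H^i(X,\cO_X(D))=0$ for $i>0$.
\item For Weil divisors $D_1,\dots,D_s$, the ring $\bigoplus_{m\in\Z^s}H^0(X,\cO_X(\sum m_iD_i))$ is strongly $F$-regular if it is finitely generated over $H^0(X,\cO_X)$.
\item A finite normal cover of $X$ which is \'etale over the smooth locus is globally $F$-regular.
\end{enumerate}
\end{lem}

\begin{proof}
For the first part of (1) see \cite{PS}. For the second, fix a sufficiently ample effective divisor $H$. Then $\cO_X(D)$ is a summand of some $F^e_*\cO_X(p^eD+H)$, and Fujita vanishing applies.

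For (2), choose a homogeneous element $c\ne 0$ whose inversion makes the ring regular. The twists of a splitting along the divisor of $c$ form a $p^{-e}$-linear map sending $c$ to $1$. For (3), pull back a splitting along a divisor with smooth affine complement. In both cases we conclude by \cite[Theorem 3.9]{SS}.
\end{proof}

After composition with a power of Frobenius, a very free curve becomes very free in the sense of \cite[\S 2.3]{JLR}. Its general deformation then passes through a general point and avoids any given closed subset of codimension two.

\begin{lem}\label{birational}
Let $X$ be a normal projective variety containing a very free curve, and let $W$ be a smooth projective model of $X$. Then $W$ contains a very free curve, and $H^0(W,\Omega_W^{\otimes m})=0$ for $m\ge 1$.
\end{lem}

\begin{proof}
We may assume that the curve $C$ avoids the indeterminacy locus of $X\dashrightarrow W$ and meets the locus where this map is an isomorphism. Then $T_X|_C\to T_W|_C$ is generically surjective, so $T_W|_C$ is ample. A section of $\Omega_W^{\otimes m}$ vanishes along all very free curves, hence at a general point.
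\end{proof}

We use two recent theorems.

\begin{thm}[{\cite[Theorems 1.3 and 1.8]{JLR}}]\label{jlr}
Let $X$ be a projective globally $F$-regular variety.
\begin{enumerate}
\item Every quotient of $T_X$ has pseudo-effective first Chern class.
\item If no torsion-free quotient of $T_X$ of positive rank has numerically trivial first Chern class, then $X$ contains a very free curve.
\end{enumerate}
\end{thm}

\begin{thm}[{\cite{JL}}]\label{index}
Let $Y$ be a Fano threefold with canonical singularities over an algebraically closed field of characteristic zero. If $-K_Y\sim_\Q qL$ for an integer $q$ and a Weil divisor $L$, then $q\le 66$.
\end{thm}

\begin{lem}\label{negative}
Let $X$ be a globally $F$-regular Fano threefold with smooth locus $U$. Then $H^0(U,\Omega^i_U(mK_X))=0$ for $i=1,2$ and $m>0$.
\end{lem}

\begin{proof}
A nonzero section gives a nonzero map $T_X\to\cO_X(mK_X)$ if $i=1$, and $\cO_X(-(m+1)K_X)\to T_X$ if $i=2$. Take the image in the first case, and the cokernel modulo torsion in the second. We obtain a quotient of $T_X$ with first Chern class $mK_X-E$ for some $E\ge 0$. This contradicts Theorem \ref{jlr}(1).
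\end{proof}

\section{Terminal singularities and $p$-torsion}\label{s-local}

In this section $p\ge 17$. We need part of the Mori--Reid classification of terminal singularities \cite{Mori,Reid}, including the case where the index is divisible by $p$. We prove what we need by adapting their arguments.

\begin{nota}\label{cover}
Let $P$ be a closed point of a terminal strongly $F$-regular threefold $X$, and put $\cO=\cO_{X,P}$. Let $\Gamma\subset\Cl(\cO)$ be a finite subgroup containing $K_X$. Choose a homomorphism $\lambda\mapsto D_\lambda$ from $\Lambda=\Z^s$ to the group of Weil divisors which induces a surjection $\Lambda\to\Gamma$, with kernel $\Lambda_0$. Put
\[
\cA=\bigoplus_{\lambda\in\Lambda}\cO(D_\lambda)\chi^\lambda .
\]
This ring is strongly $F$-regular by Lemma \ref{standard}. Over the punctured spectrum of $\cO$ its spectrum is a torsor under $\mathbb G_m^s$. Since $K_X\in\Gamma$, it is Gorenstein. It has a unique maximal homogeneous ideal $\mathfrak M$, and $\cA/\mathfrak M\cong k[\Lambda_0]$.

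Choose homogeneous units $t_1,\dots,t_s$ whose degrees form a basis of $\Lambda_0$, and set
\[
A=\cA/(t_1-1,\dots,t_s-1).
\]
This is a three-dimensional Gorenstein local ring, graded by $\Gamma$, with $A_0=\cO$. Its punctured spectrum is a torsor over that of $\cO$ under the diagonalizable group scheme $G$ dual to $\Gamma$.
\end{nota}

\begin{lem}\label{hypersurface}
The embedding dimension of $A$ is at most $4$.
\end{lem}

\begin{proof}
The graded $k[\Lambda_0]$-module $\mathfrak M/\mathfrak M^2$ is free. Hence $A$ has the same embedding dimension $v$ as the three-dimensional local ring $(C,\mathfrak n)=\cA_{\mathfrak M}$. Suppose that $v\ge 5$, and let $J$ be a minimal reduction of $\mathfrak n$. Since $C$ is strongly $F$-regular, the Brian\c con--Skoda theorem \cite{HH} gives $\mathfrak n^3\subset J$. As $C/J$ is Gorenstein, its Hilbert function is $(1,v-3,1)$. So $v=e(C)+\dim C-2$.

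By Sally's theorem \cite{Sally}, the associated graded ring of a Gorenstein local ring satisfying this equality is Gorenstein. Here its $a$-invariant is $2-3=-1$. It follows that the extended Rees algebra of $\mathfrak n$ is Gorenstein with canonical module generated in degree zero. The blow-up of $\mathfrak n$ therefore has trivial dualizing sheaf. On its normalization we find an exceptional divisor $E$ over $\Spec\cA$ of log discrepancy at most $1$.

The divisor $E$ is invariant under $\mathbb G_m^s$, and its centre lies over $P$. Thus $\operatorname{ord}_E$ restricts on $k(X)$ to $c\operatorname{ord}_{E'}$, where $c\ge 1$ is an integer and $E'$ is a divisor over $P$. By invariance, $\operatorname{ord}_E$ is a monomial valuation in a uniformizer of $E'$ and the characters $\chi_1,\dots,\chi_s$. A pluricanonical generator of $\cA$ is obtained from one of $\cO$ by multiplying with the corresponding power of $\dlog\chi_1\wedge\dots\wedge\dlog\chi_s$. Hence the log discrepancy of $E$ is $c$ times that of $E'$. The latter exceeds $1$ because $X$ is terminal, a contradiction.
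\end{proof}

If $A$ is singular, we can therefore write
\[
\widehat A=k[[x_1,\dots,x_4]]/(F),\qquad F\in(x_1,\dots,x_4)^2,
\]
with $F$ homogeneous and $x_i$ homogeneous of degree $a_i\in\Gamma$. The group $G$ acts freely on the hypersurface away from the origin. So the fixed locus in $\mathbb A^4$ of a nontrivial subgroup scheme of $G$ is either the origin or an axis not contained in the hypersurface.

Let $N\supset\Z^4$ be the lattice of weights $\alpha\in\Q^4$ which are integral on all $G$-invariant Laurent monomials. If all $\alpha_i>0$, let $\alpha(F)$ be the least weight of a monomial of $F$.

\begin{lem}\label{weights}
If $\alpha\in N$ and all $\alpha_i>0$, then $\sum\alpha_i>\alpha(F)+1$.
\end{lem}

\begin{proof}
We may assume that $\alpha$ is primitive. The completed germ of $X$ is a divisor in the toric germ $T=\mathbb A^4/G$, and $T$ is regular along $X\setminus\{P\}$. Let $\pi\colon T'\to T$ be the toric blow-up given by $\alpha$, with exceptional divisor $E$, and let $X'$ be the strict transform of $X$. Then
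\[
K_{T'}+X'=\pi^*(K_T+X)+\Big(\sum\alpha_i-1-\alpha(F)\Big)E .
\]
Restrict this to the normalization of $X'$. The different is effective, and $E$ restricts to a nonzero effective exceptional $\Q$-divisor. Since $X$ is terminal, the coefficient of $E$ is positive.
\end{proof}

\begin{prop}\label{wild}
Suppose that $p$ divides $r=|\Gamma|$. Then
\[
\widehat A\cong k[[x_1,\dots,x_4]]/(x_1x_2+g(x_3^r,x_4)),\qquad g(0,x_4)\ne 0,
\]
where the $x_i$ have degrees $(a,-a,c,0)$, each of $a$ and $c$ generates $\Gamma$, and $c$ is the class of $-K_X$.
\end{prop}

\begin{proof}
We use the terminal lemma \cite[\S 5]{Reid}, which is a combinatorial statement. It says that if $b_1,b_2,b_3$ are prime to $n$ and the fractional parts satisfy $\sum_i\langle jb_i/n\rangle>1$ for $0<j<n$, then two of the $b_i$ add up to zero modulo $n$.

If $A$ is regular, then $X$ is formally an isolated terminal toric quotient singularity. The terminal lemma gives the result with $g=x_4$. Assume that $A$ is singular.

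For $\alpha\in N\cap(0,1)^4$ put $\alpha'=(1,1,1,1)-\alpha$. Since $F$ is homogeneous, $\alpha(F)+\alpha'(F)$ is a positive integer. It is less than $2$ by Lemma \ref{weights}. Hence
\begin{equation}\label{sum}
\alpha(F)+\alpha'(F)=1 .
\end{equation}
Fix a surjection $\Gamma\to\Z/p$, that is, a subgroup $\mu_p\subset G$. Let $b_i$ be the image of $a_i$, and put $b=(b_1,\dots,b_4)$.

\begin{step}
Suppose that all $b_i\ne 0$, and apply (\ref{sum}) to $\alpha=\langle jb/p\rangle$ for $0<j<p$. It shows that the degree of $F$ is nonzero in $\Z/p$, and that $\alpha(F)=1/p$ for some $j$. But every monomial of $F$ has weight at least $2/p$. So we may assume that $b_4=0$.

By the description of the fixed loci, $b_1,b_2,b_3$ are nonzero and $F$ contains a power of $x_4$. In particular, $F$ is $\mu_p$-invariant.
\end{step}

\begin{step}
Take $\alpha=(\langle jb_1/p\rangle,\langle jb_2/p\rangle,\langle jb_3/p\rangle,1)$. Then $\alpha(F)$ is a positive integer smaller than $\alpha_1+\alpha_2+\alpha_3$. By the terminal lemma we may assume that $b_2=-b_1$, and then $\alpha(F)=1$.

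Choose $j$ with $\{\alpha_1,\alpha_2\}=\{\frac{p-1}{2p},\frac{p+1}{2p}\}$ and $\alpha_3>\frac12$. A monomial of $F$ of weight $1$ must then be quadratic in $x_1,x_2,x_3$. The squares of these variables are not $\mu_p$-invariant. After renumbering, $F$ contains $x_1x_2$ but neither $x_1^2$ nor $x_2^2$. A homogeneous change of coordinates now gives
\[
F=x_1x_2+h(x_3^p,x_4).
\]
Let $l\ge 2$ be the order of $h(0,x_4)$. It is finite because the $x_4$-axis is fixed by $\mu_p$.
\end{step}

\begin{step}
We show that $a_4=0$. Otherwise there is $\beta\in N$ with $\beta_4\in[\frac13,\frac23]$. Consider the $p$ vectors $\alpha=\langle\beta+jb/p\rangle$. At least five of them have $\alpha_1\in[\frac13,\frac23]$. At most one has $\alpha_2=0$, and at most two have $\alpha_3\notin[\frac1p,1-\frac1p]$. So we can choose $\alpha\in N\cap(0,1)^4$ with
\[
\alpha_1,\alpha_4\in[\tfrac13,\tfrac23],\qquad \alpha_3\in[\tfrac1p,1-\tfrac1p].
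\]
By (\ref{sum}), $\alpha(F)<1$. The monomial $x_3^p$ has weight at least $1$, so $\alpha(F)$ is either $\alpha_1+\alpha_2>\frac13$ or $l\alpha_4\ge\frac23$. The same holds for $\alpha'$. Thus $\alpha(F)+\alpha'(F)$ equals $2$, equals $l$, or exceeds $\frac13+\frac23$. Each case contradicts (\ref{sum}).
\end{step}

Now $F$ has degree zero, so $a_2=-a_1$. The $x_1$-axis lies in the hypersurface, so $a_1$ generates $\Gamma$. The kernel of the character $a_3$ fixes a plane, so $a_3$ generates $\Gamma$. Hence $x_3$ occurs in $F$ only through $x_3^r$. Finally, the generator of $\omega_A$ has degree $\sum a_i-\deg F=a_3$. On the other hand $(\omega_A)_\gamma\cong\cO(K_X+\gamma)$, so this degree is the class of $-K_X$.
\end{proof}

\begin{lem}\label{elephant}
Let $z\in\m_A$ be nonzero and homogeneous of degree $-K_X$, and let $S$ be the corresponding anticanonical divisor through $P$. Then $S$ has an RDP at $P$ in each of the following cases.
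\begin{enumerate}
\item $\widehat A/(z)$ is an RDP.
\item $p$ divides $|\Gamma|$, and $x_3$ occurs in the linear part of $z$ in the coordinates of Proposition \ref{wild}.
\end{enumerate}
\end{lem}

\begin{proof}
In case (1), $\cO_{S,P}=(A/(z))_0$ is a summand of a strongly $F$-regular ring, so it is a rational singularity. It is Gorenstein by adjunction.

In case (2), the equation $z=0$ can be solved for $x_3$. The solution lies in $(x_1,x_2)$ because it has nonzero degree. So $\widehat A/(z)$ is defined by $x_1x_2+g(0,x_4)$ plus an element of $(x_1,x_2)^3$. The last term can be removed by a change of coordinates, and (1) applies.
\end{proof}

We come to the global result of this section.

\begin{prop}\label{torsion}
Let $X$ be a projective terminal globally $F$-regular threefold. Then $\Cl(X)$ has no element of order $p$.
\end{prop}

\begin{proof}
Suppose that $L$ has order $p$. Lemma \ref{standard} and Serre duality give
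\[
\chi(L)=\chi(K_X+L)=0,\qquad \chi(\cO_X)=-\chi(K_X)=1 .
\]
Let $H$ be a sufficiently ample Cartier divisor, and choose general members $S\in|H-K_X|$ and $S_0\in|H|$. Then $S_0$ is a smooth surface in the smooth locus of $X$. The surface $S$ is Cohen--Macaulay with isolated singularities, hence normal. Consider the exact sequences
\begin{gather*}
0\to\cO_X(L+K_X-H)\to\cO_X(L)\to L_S\to 0,\\
0\to\cO_X(L+K_X-H)\to\cO_X(L+K_X)\to\cO_{S_0}(L+K_X)\to 0 .
\end{gather*}
The sheaf $L_S$ is Cohen--Macaulay, so it is the reflexive restriction of $L$ to $S$. Compare these sequences with those for $L=0$. Since $L|_{S_0}$ is numerically trivial, we obtain
\[
\chi(\cO_S)-\chi(L_S)=2 .
\]

Let $P$ be a point where $L$ is not Cartier, and use Notation \ref{cover} with $\Gamma=\langle K_X,L\rangle$. The sheaf $\cO_X(H-K_X)$ is globally generated, so Lemma \ref{elephant}(2) applies to the equation $z$ of $S$. Thus $S$ has an RDP at $P$. The stalks of $L_S$ and its dual are $(A/(z))_{\pm L}$, and their product lies in the maximal ideal. So $L_S$ has order exactly $p$ in the local class group of $S$. It follows that the RDP has type $A_{n_P-1}$ with $p\mid n_P$.

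Let $0<i_P<n_P$ represent the class of $L_S$ with respect to a standard generator of $\Z/n_P$. Riemann--Roch on $S$ gives
\[
\sum_P\frac{i_P(n_P-i_P)}{2n_P}=2
\]
(see \cite[\S 9]{Reid}; the computation takes place on the minimal resolution and is independent of the characteristic). In particular, some such point $P$ exists. Replacing $L$ by a multiple, we may assume that $i_P/n_P=(p-1)/2p$. Then $P$ alone contributes at least $(p^2-1)/8p$, which exceeds $2$ for $p\ge17$.
\end{proof}

\section{Two-forms and the Fano index}\label{s-forms}

In this section we prove Theorem \ref{bridge}.

\begin{nota}
Let $X$ be as in that theorem, with smooth locus $U$. Put
\[
R=\bigoplus_{m\ge0}H^0(X,\cO_X(-mK_X)),\qquad \m=R_{>0},\qquad V=\Spec R\setminus\{\m\}.
\]
The ring $R$ is strongly $F$-regular of dimension $4$, and $\omega_R$ is freely generated by an element $\eta$ of degree $1$. The preimage $V^\circ\subset V$ of $U$ is a $\mathbb G_m$-torsor over $U$, and $V\setminus V^\circ$ consists of finitely many orbits. The homogeneous localization of $R$ at $P\in X$ is the ring $\cA$ of Notation \ref{cover} for $\Lambda=\Z$ and $D_1=-K_X$. By Lemma \ref{hypersurface}, $V$ has only hypersurface singularities.
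\end{nota}

\subsection{The anticanonical ring}

\begin{prop}\label{derivation}
There are a derivation $D$ of $R$ of degree $-1$ and an element $x\in R_1$ such that $D^p=0$ and $Dx=1$.
\end{prop}

\begin{proof}
Let $0\to\cO_U\to\mathcal E\to T_U\to 0$ be the Atiyah sequence of $V^\circ\to U$. The derivations of $R$ of degree $-m$ are the sections of $\mathcal E(mK_X)$. The given $2$-form is a nonzero section of $T_U(K_X)$. It lifts to a derivation $D$ of degree $-1$, because
\[
H^1(U,\cO_U(K_X))\subset H^1(V^\circ,\cO)=0 .
\]
Here we use that $R$ is Cohen--Macaulay and that the complement of $V^\circ$ has codimension at least three. The derivation $D^p$ is a section of $\mathcal E(pK_X)$. Neither $\cO_U(pK_X)$ nor $T_U(pK_X)=\Omega^2_U((p-1)K_X)$ has nonzero sections, the latter by Lemma \ref{negative}. Thus $D^p=0$.

The Lie derivative of $\eta$ along $D$ lies in $R_{-1}\eta=0$. Hence for every rational function $z$ the form $(Dz)\eta=d(\iota_D(z\eta))$ is exact, and it is killed by the Cartier operator $C$. On the other hand, $C\colon F_*\omega_R\to\omega_R$ is surjective because $R$ is $F$-split. So there is $y\in R_{p-1}$ with $C(y\eta)=\eta$, and $y$ is not of the form $Dz$.

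The fraction field of $R$ has degree $p$ over the kernel of $D$, and $D$ acts on it by a single Jordan block. So on this field $\ker D^{p-1}=\operatorname{im}D$. Therefore $D^{p-1}y$ is a nonzero element of $R_0=k$. A scalar multiple of $D^{p-2}y$ is the required element $x$.
\end{proof}

Put $B=\ker D\subset R$ and $f=x^p\in B_p$. The Taylor operator
\[
\tau(z)=\sum_{i=0}^{p-1}\frac{(-x)^i}{i!}D^iz
\]
preserves degrees and satisfies $D\tau(z)=0$ and $\tau(z)\equiv z \pmod x$. It follows that
\begin{equation}\label{cyclic}
R=\bigoplus_{i=0}^{p-1}Bx^i,\qquad B/(f)=R/(x).
\end{equation}

\begin{prop}\label{k3}
The anticanonical divisor $S=\Proj R/(x)$ has only RDPs.
\end{prop}

\begin{proof}
Let $P\in S$, and let $r$ be the index of $K_X$ at $P$. The derivation $D$ extends to $\cA$, and $x\in\mathfrak M$. Applying $\tau$ to a homogeneous unit of degree $r$, we obtain such a unit $t$ with $Dt=0$. Thus $D$ descends to $A=\cA/(t-1)$. Since $Dx=1$, we have $x\notin\m_A^2$. If $A$ is regular, Lemma \ref{elephant}(1) applies. Assume that $A$ is singular.

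Suppose first that $p\mid r$, and take the coordinates of Proposition \ref{wild}. A lift of $D$ to the power series ring preserves $(F)$, so $DF$ has no linear terms. This forces $Dx_1,Dx_2\in\m_A$. The variable $x_4$ has degree zero, so it does not occur in the linear part of $x$. Since $Dx=1$, the variable $x_3$ must occur there. Now Lemma \ref{elephant}(2) applies.

Suppose next that $p\nmid r$. Then $\Spec A$ is a tame cyclic cover, \'etale outside $P$, so it is terminal \cite[\S 2.3]{Kol13}. The surface $S$ is smooth along $U$ because $dx$ vanishes nowhere on $V^\circ$. Hence $A/(x)$ has an isolated singularity. Using $\tau$, choose generators $x,y_1,y_2,y_3$ of $\m_A$ with $Dy_i=0$. Then $D$ is induced by $\partial/\partial x$, so all the derivatives $\partial^iF/\partial x^i$ lie in $(F)$. Put $g=F|_{x=0}$. For $i<p$ the coefficient of $x^i$ in $F$ is divisible by $g$, that is,
\[
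F=u\,g(y_1,y_2,y_3)+x^ph
\]
with $u$ a unit.

Assume that $g=0$ is not an RDP. We recall the recognition of RDPs from their equations (\cite[4.25]{KM}; it is the same for $p>5$, see \cite{Artin}). Up to a unit and a change of the $y_i$, one of the following holds:
\begin{itemize}
\item $g$ has multiplicity at least $3$;
\item $g=y_1^2+g_1(y_2,y_3)$, where $g_1$ has multiplicity at least $4$;
\item $g=y_1^2+y_2^3+g_2(y_2,y_3)$, where $g_2$ has multiplicity at least $4$ and contains none of $y_3^4$, $y_2y_3^3$, $y_3^5$.
\end{itemize}
Give the $y_i$ the weights $(1,1,1)$, $(2,1,1)$ or $(3,2,1)$ respectively, and let $w\le 6$ be their sum. Then $g$ has weight at least $w$. Give $x$ the weight $1$. Since $p>6$, we get $\alpha(F)\ge w=\sum\alpha_i-1$. This contradicts Lemma \ref{weights}, applied to the terminal germ $\Spec A$ with the trivial group. So Lemma \ref{elephant}(1) applies.
\end{proof}

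\subsection{Lifting to characteristic zero}

The next proof uses the familiar Cartier operator argument for Akizuki--Nakano vanishing, applied on the cone. Compare \cite{Kawakami} and \cite{DF}; the latter proves unobstructedness for $F$-split Gorenstein terminal Fano threefolds. Let $L_R$ denote the cotangent complex of $R$ over $k$.

\begin{prop}\label{unobstructed}
The degree zero part of $\Ext^2_R(L_R,R)$ vanishes.
\end{prop}

\begin{proof}
The ring $R$ has depth $4$, and $L_R|_V=\Omega_V$ because $V$ has hypersurface singularities. Hence
\[
\Ext^2_R(L_R,R)=\Ext^2_V(\Omega_V,\cO_V)=\Ext^2_R(\Omega_R,R).
\]
This module has finite length, as $\Omega_V$ locally has projective dimension at most one. By graded local duality, its part of degree $d-1$ is dual to $H^2_\m(\Omega_R)_{-d}=H^1(V,\Omega_V)_{-d}$. So it suffices to construct, for every $d>0$, an additive injection
\[
H^1(V,\Omega_V)_{-d}\hookrightarrow H^1(V,\Omega_V)_{-pd}.
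\]

Let $j\colon V^\circ\to V$ be the inclusion. The sheaf $\Omega_V$ has depth at least two along $V\setminus V^\circ$, so $\Omega_V=j_*\Omega_{V^\circ}$. Let $\mathcal Z\subset F_*\Omega_V$ be the sheaf of forms which are closed on $V^\circ$. The module $F_*R/R$ is a summand of $F_*R$, so it is maximal Cohen--Macaulay. The corresponding sheaf $\mathcal C$ therefore satisfies
\[
R^1j_*(\mathcal C|_{V^\circ})=0,\qquad H^1(V,\mathcal C)=H^2(V,\mathcal C)=0 .
\]
Pushing forward the Cartier sequence from $V^\circ$, we obtain an exact sequence $0\to\mathcal C\to\mathcal Z\to\Omega_V\to0$. It yields
\[
H^1(V,\mathcal Z)_{-pd}\cong H^1(V,\Omega_V)_{-d}.
\]

The kernel of $H^1(V,\mathcal Z)\to H^1(V,F_*\Omega_V)$ is a subquotient of $H^0(V^\circ,\Omega^2)$. The part of degree $-m$ of the last group consists of the sections of an extension of $\Omega^1_U(mK_X)$ by $\Omega^2_U(mK_X)$. It vanishes for $m>0$ by Lemma \ref{negative}. This gives the injection.
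\end{proof}

\begin{proof}[Proof of Theorem \ref{bridge}]
By (\ref{cyclic}), $R$ is graded by $\Z\oplus\Z/p$, where $x$ has degree $(1,1)$ and $B_m$ has degree $(m,0)$. The obstruction to lifting this graded algebra from $W_n(k)$ to $W_{n+1}(k)$ lies in the part of degree $(0,0)$ of $\Ext^2_R(L_R,R)$ \cite[IV.2]{Illusie}. By Proposition \ref{unobstructed}, there are compatible graded liftings for all $n$. Take the inverse limit in each degree, and then the subring of degree zero for $\Z/p$. We obtain a flat, finitely generated, graded $W(k)$-algebra $\cB$ with $\cB/p\cB=B$. Let $K$ be an algebraic closure of the fraction field of $W(k)$, and put $Y=\Proj\cB_K$.

The ring $B$ is a summand of $R$, so it is strongly $F$-regular. An excellent local ring is pseudo-rational if its quotient by a nonzerodivisor is $F$-rational \cite{MS}, and pseudo-rationality localizes \cite[\S4]{LT}. Apply this at the maximal homogeneous ideal of $\cB$. We find that $\cB_K$ has rational singularities at its vertex, and hence everywhere. By \cite{Boutot}, $Y$ is a normal threefold with rational singularities.

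The ring $B/(f)=R/(x)$ is Gorenstein with $a$-invariant zero. Thus $\omega_B\cong B(-p)$, and consequently $\omega_{\cB_K}\cong\cB_K(-p)$.

Let $\Sigma\subset\Proj\cB$ be the closed set of points whose homogeneous localization has no unit of degree one. Lift $f$ to $\tilde f\in\cB_p$, and put $\mathcal S=\Proj\cB/(\tilde f)$. This is a flat family with special fibre $S$. At a point of $S\cap U$, the operator $\tau$ provides a unit of degree one killed by $D$. So $\Sigma\cap\mathcal S$ has finite special fibre, and hence finite generic fibre. Since $\mathcal S_K$ supports an ample divisor, $\dim\Sigma_K\le 1$.

Over $Y\setminus\Sigma_K$ the punctured cone is a $\mathbb G_m$-torsor. Therefore $\cO_Y(1)$ defines an ample $\Q$-Cartier Weil divisor $L$, and
\[
-K_Y\sim pL\sim\mathcal S_K .
\]

It remains to check that $Y$ is canonical. Outside $\mathcal S_K$, the divisor $K_Y$ is Cartier and the singularities are rational, so they are canonical. The surface $\mathcal S_K$ has only RDPs, by Proposition \ref{k3} and the same deformation result as above. It is Cartier in codimension two on $Y$. By inversion of adjunction \cite[Theorem 5.50]{KM}, the pair $(Y,\mathcal S_K)$ is plt near $\mathcal S_K$. Since $K_Y+\mathcal S_K$ is Cartier, the discrepancies of exceptional divisors over this neighbourhood are non-negative. So $Y$ is canonical there as well.
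\end{proof}

\section{The proof of the main theorem}\label{s-main}

\begin{prop}\label{noforms}
Let $X$ be a terminal globally $F$-regular Fano threefold in characteristic $p>61$, with smooth locus $U$. Then
\[
H^0(U,\Omega^1_U)=H^0(U,\Omega^2_U)=0 .
\]
\end{prop}

\begin{proof}
We have $p\ge67$, so Theorems \ref{bridge} and \ref{index} give $H^0(U,\Omega^2_U)=0$. In particular, every $1$-form on $U$ is closed, and the Cartier operator acts on the finite-dimensional space $H^0(U,\Omega^1_U)$. Its kernel is $H^0(U,F_*\cO_U/\cO_U)$. This vanishes because $U$ is $F$-split and $H^0(U,\cO_U)=k$. So the Cartier operator is bijective, and $H^0(U,\Omega^1_U)$ is spanned by fixed vectors. These are the logarithmic forms. The exact sequence of \'etale sheaves
\[
0\to\cO_U^\times\xrightarrow{\ p\ }\cO_U^\times\xrightarrow{\dlog}\Omega^1_{U,\log}\to0
\]
identifies them with the $p$-torsion of $\operatorname{Pic}(U)=\Cl(X)$. This is zero by Proposition \ref{torsion}.
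\end{proof}

\begin{proof}[Proof of Theorem \ref{fano}]
Suppose that $X$ contains no very free curve. By Theorem \ref{jlr}(2), $T_X$ has a torsion-free quotient of rank $i>0$ whose first Chern class $N$ is numerically trivial. Since $-K_X$ is ample, $i$ is $1$ or $2$. Taking determinants, we obtain a nonzero map $\cO_U(-N)\to\Omega^i_U$.

A Cartier multiple of $N$ has Euler characteristic $\chi(\cO_X)=1$ and no higher cohomology, by Lemma \ref{standard}. So it is effective, and hence trivial. Thus $N$ is torsion. Its order is prime to $p$ by Proposition \ref{torsion}.

Let $X_1\to X$ be the cyclic cover defined by $N$. It is tame and \'etale over $U$, so $X_1$ is a terminal Fano threefold. It is globally $F$-regular by Lemma \ref{standard}. The pullback of $N$ is trivial, so the smooth locus of $X_1$ carries a nonzero $i$-form. This contradicts Proposition \ref{noforms}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
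By \cite[Proposition 3.3, Theorem 3.1 and Lemma 1.5]{GLPSTZ}, $W$ is birational to a projective $\Q$-factorial terminal globally $F$-regular threefold $X$ with a Mori fibre space structure $X\to Z$. If $\dim Z>0$, then $X$ is separably rationally connected by \cite[Theorem 0.2]{GLPSTZ}. So $W$ contains a very free rational curve. If $\dim Z=0$, then $X$ contains a very free curve by Theorem \ref{fano}. In both cases Lemma \ref{birational} completes the proof.
\end{proof}

\begin{rem}\label{three-primes}
The proof works for every prime $p\ge17$ for which there is no canonical Fano threefold $Y$ in characteristic zero with $K_Y$ divisible by $p$ in $\Cl(Y)$. To extend Theorem \ref{main} to $p=47$, $53$ or $59$, it would suffice to exclude that index in characteristic zero.
\end{rem}

\section{On separable rational connectedness}\label{s-examples}

In this section we prove Theorem \ref{examples}. We use weights $(a_1,\dots,a_4)$ with $a_2+a_3+a_4=p$, taken from Reid's list of $95$ families \cite{Fletcher}, and a form $g(y_1,\dots,y_4)$ of degree $\sum a_i$. For $p\ne29$ put
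\[
g=y_4^2+y_3^b+y_2^c+y_1^ey_2
\]
with the following data.
\[
\begin{array}{c|c|c||c|c|c}
p&(a_1,a_2,a_3,a_4)&(b,c,e)&p&(a_1,a_2,a_3,a_4)&(b,c,e)\\ \hline
7&(1,2,1,4)&(8,4,6)&31&(5,1,12,18)&(3,36,7)\\
11&(1,2,3,6)&(4,6,10)&37&(5,2,14,21)&(3,21,8)\\
13&(3,1,4,8)&(4,16,5)&41&(1,6,14,21)&(3,7,36)\\
17&(1,2,6,9)&(3,9,16)&43&(5,3,16,24)&(3,16,9)\\
19&(1,4,5,10)&(4,5,16)&61&(5,6,22,33)&(3,11,12)\\
23&(1,3,8,12)&(3,8,21)&&&
\end{array}
\]
In each case $p\nmid 2bc(c-1)e$. For $p=29$ take the weights $(1,4,10,15)$ and
\[
g=y_4^2+y_3^3+y_2^5y_3+y_1^{26}y_2 .
\]
All the weights are prime to $p$. For general $\lambda\in k$ define
\[
X=\{F=0\}\subset\mathbb P(1,a_1,\dots,a_4),\qquad F=x^py_1+g+\lambda y_1y_2y_3y_4 .
\]
Let $R=k[x,y_1,\dots,y_4]/(F)$, and let $V$ be its punctured spectrum. The residue form $\eta$ generating $\omega_R$ has degree $1$.

\begin{lem}\label{sing}
The variety $V$ is smooth along $x=0$. It is singular along at most finitely many orbits, and there the Hessian of $F$ has rank at least two.
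\end{lem}

\begin{proof}
The finiteness follows from the first assertion, since $x=0$ is ample. The other two conditions are open in $\lambda$, so we may check them for $\lambda=0$.

Let $p\ne29$. A singular point satisfies
\[
y_3=y_4=0,\qquad cy_2^{c-1}+y_1^e=0,\qquad x^p+ey_1^{e-1}y_2=0 .
\]
Away from the origin this forces $xy_1y_2\neq0$. The Hessian in the variables $y_2,y_4$ is then nondegenerate.

For $p=29$ the equations are
\[
y_4=0,\quad 3y_3^2+y_2^5=0,\quad 5y_2^4y_3+y_1^{26}=0,\quad x^p+26y_1^{25}y_2=0 .
\]
Away from the origin they force $xy_1y_2y_3\ne0$. The Hessian in the variables $y_3,y_4$ is then nondegenerate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{examples}]
The derivation $D=\partial/\partial x$ kills $F$, so it acts on $R$ with degree $-1$. Let $\epsilon$ be the Euler vector field. The $2$-form $\sigma=\iota_\epsilon\iota_D\eta$ is nonzero, $\mathbb G_m$-invariant and horizontal. So it descends to a rational $2$-form on $X$. At a point where $V$ is smooth and the stabilizer is trivial, $X$ is smooth and $\sigma$ is regular.

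We examine the remaining points of $X$. At each of them some $y_i$ is nonzero. As $p\nmid a_i$, the slice $y_i=1$ is an \'etale chart of the quotient stack, and $D$ is tangent to it. We use the following observation. If $h$ vanishes along a prime divisor $E$ of a smooth variety, then $h\dlog u_1\wedge\dlog u_2$ is regular at the generic point of $E$ for all nonzero rational functions $u_1,u_2$.

First take a point with stabilizer $\mu_r$, where $r>1$. It lies on $x=0$, so the slice is smooth. Since $Dx=1$, it has local eigencoordinates $x,u,v$. Both $x$ and $\eta$ have weight $1$, so $u$ and $v$ have weights $s$ and $-s$ for some $s$. The hypersurface $F|_{x=0}=0$ in $\mathbb A^4$ has an isolated singularity. So it is irreducible, and its generic stabilizer is trivial because $\gcd(a_1,\dots,a_4)=1$. Hence $s$ is prime to $r$, and the point is a terminal quotient singularity $\frac1r(1,s,-s)$. Since $p\nmid r$, the form $\sigma$ is a sum of terms $h\dlog u_1\wedge\dlog u_2$, where $u_1,u_2\in\{x^r,u^r,v^r\}$ and $h$ is an invariant function vanishing at the point. Thus $\sigma$ is regular along every divisor over this point.

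Next take a point where $V$ is singular. There $x$ has a nonzero value $x_0$ on the slice, and the stabilizer is trivial. Put $\xi=x-x_0$. The equation of the slice involves $\xi$ only through $\xi^p$. By Lemma \ref{sing}, it can be written \'etale locally as
\[
uv+h(w,\xi^p)=0,\qquad Du=Dv=Dw=0,
\]
where $u,v,w$ vanish at the point. The singularity is isolated, so $h\ne0$. Up to units, $\sigma$ and the generator of $\omega_X$ are
\[
w\dlog u\wedge\dlog w\qquad\text{and}\qquad w\xi\dlog u\wedge\dlog w\wedge\dlog\xi .
\]
So along every divisor over this point, $\sigma$ is regular and the log discrepancy is at least $2$. The singularity has a hyperplane section of type $A$, so it is also strongly $F$-regular.

We have shown that $X$ is terminal with $-K_X=\cO_X(1)$, and that $\sigma$ is regular along every divisor over $X$. Hence $H^0(W,\Omega_W^2)\ne0$ for every smooth projective model $W$. Since $\Omega^2_W\subset\Omega_W^{\otimes2}$, Lemma \ref{birational} shows that $W$ contains no very free curve. In particular, $X$ is not separably rationally connected.

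Finally, the coefficient of $(y_1y_2y_3y_4)^{p-1}$ in $F^{p-1}$ is a monic polynomial of degree $p-1$ in $\lambda$. By Fedder's criterion, $R$ is $F$-split for general $\lambda$. It is Gorenstein with negative $a$-invariant, and its punctured spectrum is strongly $F$-regular. Therefore $R$ is strongly $F$-regular \cite{FW}. So are its Veronese subrings, and $X$ is globally $F$-regular by \cite[Proposition 5.3]{SS}.
\end{proof}

\begin{thebibliography}{GLPSTZ}

\bibitem[Art]{Artin} M. Artin, \emph{Coverings of the rational double points in characteristic $p$}, Complex analysis and algebraic geometry, Iwanami Shoten, 1977, 11--22.

\bibitem[Bou]{Boutot} J.-F. Boutot, \emph{Singularit\'es rationnelles et quotients par les groupes r\'eductifs}, Invent. Math. \textbf{88} (1987), 65--68.

\bibitem[DF]{DF} \emph{Differential forms on $F$-singularities}, preprint, arXiv:2612.29849.

\bibitem[FW]{FW} R. Fedder and K.-i. Watanabe, \emph{A characterization of $F$-regularity in terms of $F$-purity}, Commutative algebra (Berkeley, 1987), Springer, 1989, 227--245.

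\bibitem[GLPSTZ]{GLPSTZ} Y. Gongyo, Z. Li, Zs. Patakfalvi, K. Schwede, H. Tanaka and R. Zong, \emph{On rational connectedness of globally $F$-regular threefolds}, Adv. Math. \textbf{280} (2015), 47--78.

\bibitem[GNT]{GNT} Y. Gongyo, Y. Nakamura and H. Tanaka, \emph{Rational points on log Fano threefolds over a finite field}, J. Eur. Math. Soc. \textbf{21} (2019), 3759--3795.

\bibitem[Har]{Hara} N. Hara, \emph{Classification of two-dimensional $F$-regular and $F$-pure singularities}, Adv. Math. \textbf{133} (1998), 33--53.

\bibitem[HH]{HH} M. Hochster and C. Huneke, \emph{Tight closure, invariant theory, and the Brian\c con--Skoda theorem}, J. Amer. Math. Soc. \textbf{3} (1990), 31--116.

\bibitem[IF]{Fletcher} A. R. Iano-Fletcher, \emph{Working with weighted complete intersections}, Explicit birational geometry of 3-folds, Cambridge Univ. Press, 2000, 101--173.

\bibitem[Ill]{Illusie} L. Illusie, \emph{Complexe cotangent et d\'eformations I}, Lecture Notes in Math. 239, Springer, 1971.

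\bibitem[JL]{JL} C. Jiang and H. Liu, \emph{A canonical Fano threefold has Fano index $\le 66$}, preprint, 2025.

\bibitem[JLR]{JLR} E. Jovinelly, B. Lehmann and E. Riedl, \emph{Globally $F$-regular varieties are rationally chain connected}, preprint, arXiv:2611.25068.

\bibitem[Kaw]{Kawakami} T. Kawakami, \emph{Bogomolov--Sommese type vanishing for globally $F$-regular threefolds}, arXiv:1911.08240.

\bibitem[Kol1]{Kol95} J. Koll\'ar, \emph{Nonrational hypersurfaces}, J. Amer. Math. Soc. \textbf{8} (1995), 241--249.

\bibitem[Kol2]{Kol13} J. Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge Univ. Press, 2013.

\bibitem[KM]{KM} J. Koll\'ar and S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.

\bibitem[LT]{LT} J. Lipman and B. Teissier, \emph{Pseudo-rational local rings and a theorem of Brian\c con--Skoda about integral closures of ideals}, Michigan Math. J. \textbf{28} (1981), 97--116.

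\bibitem[MS]{MS} L. Ma and K. Schwede, \emph{Singularities in mixed characteristic via perfectoid big Cohen--Macaulay algebras}, Duke Math. J. \textbf{170} (2021), 2815--2890.

\bibitem[Mor]{Mori} S. Mori, \emph{On $3$-dimensional terminal singularities}, Nagoya Math. J. \textbf{98} (1985), 43--66.

\bibitem[Oka]{Okada} T. Okada, \emph{Stable rationality of orbifold Fano $3$-fold hypersurfaces}, J. Algebraic Geom. \textbf{28} (2019), 99--138.

\bibitem[OPTWX]{OPTWX} E. A. \"Ozavc{\i}, Zs. Patakfalvi, K. Tucker, J. Waldron and Z. Xu, \emph{On rational chain connectedness of globally $+$-regular varieties}, preprint, arXiv:2602.16945.

\bibitem[PS]{PS} Zs. Patakfalvi and K. Schwede, \emph{Depth of $F$-singularities and base change of relative canonical sheaves}, J. Inst. Math. Jussieu \textbf{13} (2014), 43--63.

\bibitem[Rei]{Reid} M. Reid, \emph{Young person's guide to canonical singularities}, Proc. Sympos. Pure Math. 46, Part 1, Amer. Math. Soc., 1987, 345--414.

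\bibitem[Sal]{Sally} J. D. Sally, \emph{Tangent cones at Gorenstein singularities}, Compositio Math. \textbf{40} (1980), 167--175.

\bibitem[SS]{SS} K. Schwede and K. E. Smith, \emph{Globally $F$-regular and log Fano varieties}, Adv. Math. \textbf{224} (2010), 863--894.

\bibitem[Smi]{Sm} K. E. Smith, \emph{Globally $F$-regular varieties: applications to vanishing theorems for quotients of Fano varieties}, Michigan Math. J. \textbf{48} (2000), 553--572.

\end{thebibliography}

\end{document}
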